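\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Global exact controllability]{Global exact controllability in arbitrary time for the von Karman plate equation with localized control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a von Karman plate can be steered between any two finite energy states, in any prescribed time, by a transversal force supported in an arbitrarily thin connected neighbourhood of its boundary. Neither the states nor the loads are assumed to be small, and no unique continuation property of the von Karman system is used.
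\end{abstract}

\maketitle

\section{Introduction}

This paper is devoted to the exact controllability of the von Karman plate equation
\begin{equation}\label{eq}
u_{tt}+\Delta^{2}u+f(u)=[u,v(u)+F_{0}]+p+1_{\omega}g,\qquad (t,x)\in(0,T)\times\Omega,
\end{equation}
with the initial conditions
\begin{equation}\label{ic}
u(0,x)=u_{0}(x),\quad u_{t}(0,x)=u_{1}(x),\qquad x\in\Omega .
\end{equation}
Here $\Omega\subset\R^{2}$ is a bounded domain with $C^\infty$ boundary $\Gamma$ and outer normal $\nu$, $g$ is the control, and
\[
[u,w]=u_{x_1x_1}w_{x_2x_2}+u_{x_2x_2}w_{x_1x_1}-2u_{x_1x_2}w_{x_1x_2}.
\]
The Airy stress function is $v(u)=v(u,u)$, where $v(u,w)$ is defined by
\begin{equation}\label{airy}
\Delta^{2}v(u,w)=-[u,w]\ \text{ in }\Omega,\qquad v(u,w)\in H_{0}^{2}(\Omega).
\end{equation}
The control region $\omega$, the loads $F_0$, $p$ and the function $f$ are subject to the conditions
\begin{equation}\label{om}
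\omega\subset\Omega\ \text{ is open and connected, and }\ K:=\Omega\setminus\omega\ \text{ is compact},
\end{equation}
\begin{equation}\label{loads}
F_{0}\in W^{2,\infty}(\Omega),\qquad p\in L^{2}(\Omega),\qquad f\in C^{1}(\R).
\end{equation}
The classical model corresponds to $f=0$.

The plate may be clamped, hinged or free. We describe these boundary conditions by a space $\V$ and the form
\[
b(u,w)=\int_{\Omega}\big(\Delta u\,\Delta w-(1-\mu)[u,w]\big)dx,\qquad u,w\in\V .
\]
For the clamped plate ($u=\partial_\nu u=0$ on $\Gamma$) we take $\V=H_{0}^{2}(\Omega)$ and $\mu=1$. For the hinged plate ($u=\Delta u=0$ on $\Gamma$) we take $\V=H^{2}(\Omega)\cap H_{0}^{1}(\Omega)$ and $\mu=1$. For the free plate, $\V=H^{2}(\Omega)$ and $\mu\in(0,1)$ is the Poisson ratio. Let $\|\cdot\|$ and $(\cdot,\cdot)$ be the norm and the inner product of $L^2(\Omega)$. In all three cases $b$ is nonnegative and
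\begin{equation}\label{coer}
\|u\|_{H^{2}}^{2}\le C\big(b(u,u)+\|u\|^{2}\big),\qquad\forall u\in\V .
\end{equation}
We denote by $A$ the self-adjoint operator in $L^2(\Omega)$ generated by $b$, as well as its extension $\V\to\V'$, and we put $\HH=\V\times L^{2}(\Omega)$. A weak solution is a function $u\in C([0,T];\V)\cap C^{1}([0,T];L^{2}(\Omega))$ which satisfies \eqref{eq} in $\V'$, with $A$ in place of $\Delta^{2}$.

We will use the sharp regularity of the Airy function (see \cite{FHLT} and \cite[Section 1.4]{CL}):
\begin{equation}\label{sharp}
\|v(u,w)\|_{W^{2,\infty}(\Omega)}\le C\|u\|_{H^{2}}\|w\|_{H^{2}},\qquad\forall u,w\in H^{2}(\Omega).
\end{equation}
By \eqref{sharp} and the embedding $H^2(\Omega)\subset L^\infty(\Omega)$, the nonlinear terms of \eqref{eq} are Lipschitz from bounded subsets of $\V$ to $L^{2}(\Omega)$. Hence, for $(u_0,u_1)\in\HH$ and $g\in L^{2}((0,T)\times\omega)$, the weak solution is unique and exists at least locally in time.

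We call \eqref{eq} \emph{globally exactly controllable in time} $T$ if, for all $(u_{0},u_{1})$ and $(z_{0},z_{1})$ in $\HH$, there is $g\in L^{2}((0,T)\times\omega)$ such that the weak solution of \eqref{eq}--\eqref{ic} exists on $[0,T]$ and
\[
u(T)=z_{0},\qquad u_{t}(T)=z_{1}.
\]

The controllability of plates has a large literature. For linear plates we refer to \cite{Lions}, and for nonlinearities of linear or slightly superlinear growth to \cite{LT,Zhang}. For the von Karman plate, Lagnese \cite{Lagnese} proved a local result, concerning small states and boundary controls. A local result for the Berger plate is given in \cite{CT}. The usual way to treat large states is to let a localized damping act for a long time, and then to apply local results. This was done for wave equations in \cite{DLZ,JL} and for nonlinear plate models in \cite{ET}. This method gives a control time which depends on the size of the states. It also rests on a unique continuation property. For the von Karman plate, the nonlocal function $v(u)$ obstructs the use of Carleman estimates, and this property was posed as an open problem in \cite[Section 1.3]{GLW}. As far as we know, it has remained open whether the von Karman plate with a localized control is globally exactly controllable in any fixed time, however large.

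Our aim is to answer this question, and we show that every positive time is sufficient. In one step we adapt an argument of Simsek and Khanmamedov \cite{SK}, who met a lack of unique continuation in the stabilization of a semilinear plate. They embedded the equation in a rescaled family, indexed by the amplitude $\lambda$, and proved by contradiction that the energy contracts uniformly in $\lambda$. In their superlinear case, the nonlinearity itself removes the lower order term of the multiplier inequality as $\lambda\to\infty$.

We use the control to enter a large amplitude regime on purpose. First we show that suitable wrinkles in $\omega$ put the whole of $K$ under an almost uniform tension $\lambda^{2}$ (see Lemma 2.2). After rescaling time, this gives a family of plate equations for which the multiplier and the contradiction scheme of \cite[Lemmas 2.3 and 2.6]{SK} yield a uniform contraction (see Lemma 2.4). By Russell's principle \cite{Russell}, the stretched plate is then controllable in a time of order $\lambda^{-1}$. On such a short interval, the remaining nonlinear terms are a small perturbation (see Lemma 2.6 and the end of Section 2).

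Passing through a large auxiliary trajectory is in the spirit of Coron's return method \cite{Coron}. The oscillating profiles of Lemma 2.2 are the corrugations of Nash and Kuiper, which were used for the Monge--Amp\`ere equation in \cite{LP}. Uniform controllability for fourth order singular perturbations of the wave equation goes back to \cite{Lions}.

We prove the following theorem.

\begin{theorem}
Let conditions \eqref{om}--\eqref{loads} hold, and let the plate be clamped, hinged or free. Then \eqref{eq} is globally exactly controllable in every time $T>0$. Moreover, on each bounded subset of $\HH\times\HH$, the control can be chosen as a Lipschitz function of the initial and final states.
\end{theorem}

\begin{remark}
If $\Omega$ is simply connected, then \eqref{om} holds for the collar $\omega=\{x\in\Omega:\operatorname{dist}(x,\Gamma)<\delta\}$ with arbitrarily small $\delta>0$. If $\Omega$ has holes, one joins the components of the collar by arbitrarily thin channels. We impose no convexity or star-shapedness on $\Omega$, and no sign or growth condition on $f$. The theorem does not cover controls acting on the boundary or near only a part of it, nor plates with rotational inertia. The proof gives no explicit bound for the cost of the control.
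\end{remark}

\section{Proof of Theorem 1.1}

Removing a small closed disc from $\omega$ if necessary, we assume that $K\neq\emptyset$. We write $\|\cdot\|_{\omega}$ and $(\cdot,\cdot)_\omega$ for the norm and the inner product of $L^{2}(\omega)$, $D^2$ for the Hessian and $I$ for the identity matrix. We set
\[
q(x)=\tfrac12|x|^{2},\qquad d=\max_{x\in\overline\Omega}|x| ,
\]
so that $D^2q=I$ and $[u,q]=\Delta u$.

Integration by parts shows that $([u,w],\varphi)$ is symmetric in $u,w,\varphi\in H^{2}(\Omega)$ if one of these functions has compact support. In particular, $b(u,w)=(\Delta u,\Delta w)$ if $u$ or $w$ has compact support. Therefore $Au=\Delta^{2}u$ in the sense of distributions, $D(A)\subset H^{4}_{loc}(\Omega)$, and compactly supported functions of $H^{4}(\Omega)$ belong to $D(A)$.

The first two lemmas produce the tension.

\begin{lemma}
Assume \eqref{om}. For every $\delta>0$ there exist $a_{1},\dots,a_{n}\in C_{c}^{\infty}(\omega)$ and unit vectors $e_{1},\dots,e_{n}$ such that the solution of
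\begin{equation}\label{Phi}
\Delta^{2}\Phi=\sum_{j=1}^{n}(e_{j}\cdot\nabla)^{2}(a_{j}^{2}),\qquad\Phi\in H_{0}^{2}(\Omega),
\end{equation}
satisfies $\|D^{2}\Phi-I\|_{C(K)}<\delta$.
\end{lemma}

\begin{proof}
As $n$, $a_j$ and $e_j$ vary, the restrictions $D^{2}\Phi|_{K}$ form a convex cone in the space of continuous symmetric matrix fields on $K$. Suppose that $I$ is not in its closure. By the Hahn--Banach theorem, there is a matrix valued measure $\sigma$ on $K$ such that the distribution $\ell(\varphi)=\int_{K}D^{2}\varphi:d\sigma$ satisfies
\begin{equation}\label{sep}
\ell(q)>0,\qquad \ell(\Phi)\le0\ \text{ for all }\Phi\text{ of the form \eqref{Phi}}.
\end{equation}

We first solve $\Delta^2z=\ell$ with clamped boundary conditions. Let $z'$ be the convolution of $\ell$ with a fundamental solution of $\Delta^{2}$, multiplied by a function of $C_{c}^{\infty}(\Omega)$ which equals $1$ near $K$. Then $z'$ is smooth outside $K$, and $\Delta^{2}z'=\ell+\varphi_{0}$ with $\varphi_{0}\in C_{c}^{\infty}(\omega)$. Let $z''\in H_{0}^{2}(\Omega)\cap C^{\infty}(\overline\Omega)$ solve $\Delta^{2}z''=\varphi_{0}$, and put $z=z'-z''$. Then
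\[
\Delta^{2}z=\ell\ \text{ in }\Omega,\qquad z\in C^{\infty}(\overline\Omega\setminus K),\qquad z=0,\ \ \nabla z=0\ \text{ on }\Gamma .
\]
For every $\Phi$ of the form \eqref{Phi}, we have
\[
\langle z,\Delta^{2}\Phi\rangle=\ell(\Phi)+(\varphi_{0},\Phi)-(\Delta^2z'',\Phi)=\ell(\Phi)\le0 .
\]
Thus $\int_{\omega}a^{2}(e\cdot\nabla)^{2}z\,dx\le0$ for all $a\in C_{c}^{\infty}(\omega)$ and all unit vectors $e$. This means that $D^{2}z\le0$ in $\omega$.

Choose $x_{*}\in\Gamma$ with $|x_{*}|=d$, and an open disc $B$ centered at $x_{*}$ whose closure does not meet $K$. Extend $z$ by zero outside $\Omega$. By the boundary conditions, $z\in W^{2,\infty}(B)$ and $D^{2}z\le0$ a.e. in $B$, so $z$ is concave in $B$. Since $z(x_{*})=0$ and $\nabla z(x_{*})=0$, we get $z\le0$ in $B$.

On the other hand, every $x\in\Omega$ close enough to $x_{*}$ is the midpoint of a chord of the circle $\{|x|=d\}$ which lies in $B$. The endpoints of this chord are not in $\Omega$, so $z$ vanishes there, and concavity gives $z(x)\ge0$. Hence $z=0$ on a nonempty open subset of $\omega$.

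Being biharmonic in $\omega$, the function $z$ is analytic there. As $\omega$ is connected, $z=0$ in $\omega$. So $z$ is a distribution with compact support in $\Omega$, and
\[
\ell(q)=\langle\Delta^{2}z,q\rangle=\langle z,\Delta^{2}q\rangle=0,
\]
contrary to \eqref{sep}.
\end{proof}

\begin{lemma}
Assume \eqref{om}. For every $\delta>0$ there exists $W\in C_{c}^{\infty}(\omega)$ such that
\begin{equation}\label{W}
\|D^{2}v(W)-I\|_{C(K)}\le\delta,\qquad
\|D^{2}v(W,w)\|_{C(K)}\le\delta\|w\|_{H^{2}},\quad\forall w\in H^{2}(\Omega).
\end{equation}
\end{lemma}

\begin{proof}
Take $a_{j}$, $e_{j}$ and $\Phi$ from Lemma 2.1, and let $\Sigma\subset\omega$ be the union of the supports of the $a_{j}$. Denote $(\xi_1,\xi_2)^{\perp}=(-\xi_2,\xi_1)$ and $\nabla^\perp W=(\nabla W)^\perp$, and define
\[
W_{k}(x)=\sqrt2\sum_{j=1}^{n}\frac{a_{j}(x)}{jk}\sin\big(jk\,e_{j}^{\perp}\cdot x\big),\qquad k\in\mathbb{N}.
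\]
Then $\|W_{k}\|_{L^{\infty}}\to0$ and, uniformly in $\Omega$,
\[
\nabla^{\perp}W_{k}=-\sqrt2\sum_{j=1}^{n}a_{j}\cos\big(jk\,e_{j}^{\perp}\cdot x\big)e_{j}+O(k^{-1}).
\]
The vectors $je_{j}^{\perp}$ have distinct lengths. So, by the Riemann--Lebesgue lemma,
\[
\nabla^{\perp}W_{k}\otimes\nabla^{\perp}W_{k}\to\sum_{j=1}^{n}a_{j}^{2}\,e_{j}\otimes e_{j}\quad\text{weakly in }L^{2}(\Omega).
\]
For smooth $W$ we have the identity
\[
-[W,W]=(W_{x_2}^{2})_{x_1x_1}-2(W_{x_1}W_{x_2})_{x_1x_2}+(W_{x_1}^{2})_{x_2x_2}
=\dv\dv\big(\nabla^{\perp}W\otimes\nabla^{\perp}W\big).
\]
Consequently, $v(W_{k})\to\Phi$ weakly in $H_{0}^{2}(\Omega)$. All these functions are biharmonic in the neighbourhood $\Omega\setminus\Sigma$ of $K$. By interior elliptic estimates, $D^{2}v(W_{k})\to D^{2}\Phi$ uniformly on $K$. Thus $W_k$ satisfies the first inequality in \eqref{W} for large $k$.

Next, for $\varphi\in H_{0}^{2}(\Omega)$,
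\[
|(\Delta v(W_{k},w),\Delta\varphi)|=|([w,\varphi],W_{k})|\le C\|W_{k}\|_{L^{\infty}}\|w\|_{H^{2}}\|\varphi\|_{H^{2}} .
\]
Since $v(W_{k},w)$ is also biharmonic in $\Omega\setminus\Sigma$, we obtain
\[
\|D^{2}v(W_{k},w)\|_{C(K)}\le C\|v(W_{k},w)\|_{H^{2}}\le C\|W_{k}\|_{L^{\infty}}\|w\|_{H^{2}},
\]
where $C$ depends on $\Sigma$, but not on $k$ or $w$. It remains to take $W=W_{k}$ with $k$ large.
\end{proof}

We now introduce the rescaled family. Fix an open set $U$ with $K\subset U$ and $\overline U\subset\Omega$. Fix also $\psi,\chi\in C_{c}^{\infty}(\Omega)$ and $\zeta\in C^{\infty}(\overline\Omega)$, with values in $[0,1]$, such that
\[
\psi=1\text{ on }U,\qquad\chi=1\text{ near }\supp\psi,\qquad\zeta=0\text{ near }K,\qquad1-\zeta\in C_{c}^{\infty}(U).
\]
For $\lambda\ge1$, consider the problem
\begin{equation}\label{fam}
y_{ss}+\lambda^{-2}Ay-\dv(\chi^{2}\nabla y)+1_{\omega}(y+y_{s})=0,\qquad (y,y_s)|_{s=0}\in\HH .
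\end{equation}
On $K$, this is the equation of a plate under the tension $\lambda^{2}$, written in the time $s=\lambda t$. For $Y=(y,y')\in\HH$ put
\[
|Y|_{\lambda}^{2}=\|y'\|^{2}+\lambda^{-2}b(y,y)+\|\chi\nabla y\|^{2}+\|y\|_{\omega}^{2}.
\]
From now on, $c$ and $C$ denote positive constants independent of $\lambda$. Since $\nabla\chi$ is supported in $\omega$, the Poincar\'e inequality for $\chi y$ and \eqref{coer} give
\begin{equation}\label{low}
\|y\|+\|\chi y\|_{H^{1}}+\lambda^{-1}\|y\|_{H^{2}}\le C|Y|_{\lambda}.
\end{equation}
In the opposite direction,
\begin{equation}\label{up}
|Y|_{\lambda}\le C\big(\lambda^{-1}\|y\|_{H^{2}}+\|y\|_{H^{1}}+\|y'\|\big).
\end{equation}
So $|\cdot|_{\lambda}$ is an equivalent Hilbert norm on $\HH$ for each $\lambda$. Problem \eqref{fam} generates a linear semigroup $\{S^{\lambda}(s)\}_{s\ge0}$ of contractions for this norm, whose generator has the domain $D(A)\times\V$. The energy $E(s)=|(y(s),y_{s}(s))|_{\lambda}^{2}$ satisfies
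\begin{equation}\label{en}
E(s_1)+2\int_{0}^{s_1}\|y_{s}\|_{\omega}^{2}\,ds=E(0),\qquad\forall s_1\ge0 .
\end{equation}

\begin{lemma}
There exist $\lambda_{1}\geq 1$ and $C>0$ such that, for $\lambda\ge\lambda_{1}$, every solution of \eqref{fam} satisfies
\begin{equation}\label{mult}
\int_{0}^{s_1}E(s)\,ds\le C\Big(E(0)+\int_{0}^{s_1}\|\chi y(s)\|^{2}ds\Big),\qquad\forall s_1\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
By density, it suffices to consider initial data in $D(A)\times\V$, for which the computations below are legitimate. We denote by $\RR$ any quantity such that
\[
|\RR|\le C\big(\|y_{s}\|_{\omega}+\|\chi y\|\big)E^{1/2}+C\lambda^{-1/2}E .
\]
By interpolation and \eqref{low},
\begin{equation}\label{lot}
\lambda^{-2}\|y\|_{H^{2}}\|y\|_{H^{1}}\le C\lambda^{-2}\|y\|_{H^{2}}^{3/2}\|y\|^{1/2}\le C\lambda^{-1/2}E ,
\end{equation}
so the left hand side of \eqref{lot} is of this type. Put
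\[
P=\int_{U}\big(y_{s}^{2}+\lambda^{-2}|\Delta y|^{2}+|\nabla y|^{2}\big)dx,\qquad
Q=\lambda^{-2}\|\zeta D^{2}y\|^{2}+\|\zeta\chi\nabla y\|^{2}.
\]

We multiply \eqref{fam} by $m=\psi\,(x\cdot\nabla y+\frac12y)$. This function has compact support, $\chi=1$ on its support, and $\|m\|\le CE^{1/2}$. In particular, $(y+y_s,m)_\omega=\RR$. With $X=\psi x$ and $\theta=\frac12(\dv X-\psi)$, integration by parts gives
\begin{align*}
\frac{d}{ds}(y_{s},m)={}&-\int_{\Omega}\theta\big(y_{s}^{2}-\lambda^{-2}|\Delta y|^{2}-|\nabla y|^{2}\big)dx\\
&-\sum_{i,j=1}^2\int_{\Omega}\partial_{i}X_{j}\big(2\lambda^{-2}\Delta y\,\partial_{i}\partial_{j}y+\partial_{i}y\,\partial_{j}y\big)dx+\RR .
\end{align*}
Here $\RR$ also contains $-\frac12(y\nabla\psi,\nabla y)$ and the terms controlled by \eqref{lot}. On $U$ we have $\theta=\frac12$ and $\partial_{i}X_{j}=\delta_{ij}$. The set $\supp\psi\setminus U$ lies in $\omega$, and $\zeta=\chi=1$ on it. Hence
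\begin{equation}\label{m1}
\frac{d}{ds}(y_{s},m)\le-\frac12P+CQ+\RR .
\end{equation}

Next, we multiply \eqref{fam} by $\zeta^{2}y\in\V$ and find
\[
\frac{d}{ds}(y_{s},\zeta^{2}y)=-\lambda^{-2}b(y,\zeta^{2}y)-\|\zeta\chi\nabla y\|^{2}-\|\zeta y\|^{2}+\RR .
\]
By the Leibniz rule, and by \eqref{coer} applied to $\zeta y\in\V$,
\[
b(y,\zeta^{2}y)\ge b(\zeta y,\zeta y)-C\|y\|_{H^{2}}\|y\|_{H^{1}}\ge c\|\zeta D^{2}y\|^{2}-C\|y\|_{H^{2}}\|y\|_{H^{1}} .
\]
Therefore
\begin{equation}\label{m2}
\frac{d}{ds}(y_{s},\zeta^{2}y)\le-cQ-\|\zeta y\|^{2}+\RR .
\end{equation}

Since $(1-\zeta)y$ has compact support in $U$, we have $\|D^{2}((1-\zeta)y)\|=\|\Delta((1-\zeta)y)\|$. It follows that
\[
\|D^{2}y\|\le\|\Delta y\|_{L^{2}(U)}+\|\zeta D^{2}y\|+C\|y\|_{H^{1}} .
\]
Together with $\|y\|_\omega^2\le\|\zeta y\|^2+\|\chi y\|^2$, this gives $E\le C(P+Q+\|\zeta y\|^{2})+\RR$. Adding \eqref{m1} and \eqref{m2} multiplied by a sufficiently large constant $\kappa$, we obtain
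\[
\frac{d}{ds}(y_{s},m+\kappa\zeta^{2}y)\le-cE+\RR\le-\frac c2E+C\big(\|y_{s}\|_{\omega}^{2}+\|\chi y\|^{2}\big)
\]
for all large $\lambda$. We integrate over $(0,s_1)$ and use $|(y_{s},m+\kappa\zeta^{2}y)|\le CE$ and \eqref{en}. This yields \eqref{mult}.
\end{proof}

\begin{lemma}
There exist $\lambda_{0}\ge1$ and $s_{0}\ge2d+3$ such that
\begin{equation}\label{contr}
|S^{\lambda}(s_{0})Y|_{\lambda}\le\tfrac12|Y|_{\lambda},\qquad\forall Y\in\HH,\ \ \forall\lambda\ge\lambda_{0}.
\end{equation}
\end{lemma}

\begin{proof}
It is enough to find $k\in\mathbb{N}$ such that $E(k)\le(1-\frac1k)E(0)$ for all $\lambda\ge k$ and all solutions of \eqref{fam}. Then \eqref{contr} follows by iteration.

Suppose that there is no such $k$. Then there are $\lambda_{k}\ge k$ and corresponding solutions $y_{k}$ whose energies satisfy
\begin{equation}\label{bad}
E_{k}(0)=1,\qquad E_{k}(k)>1-\tfrac1k .
\end{equation}
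By \eqref{low} and \eqref{en}, the sequence $\{y_{k}\}$ is bounded in $W^{1,\infty}(0,\infty;L^{2}(\Omega))$, and $\{\chi y_{k}\}$ is bounded in $L^{\infty}(0,\infty;H_{0}^{1}(\Omega))$. Passing to a subsequence, we have
\[
\left\{
\begin{array}{l}
y_{k}\to y,\quad\partial_{s}y_{k}\to y_{s}\quad\text{weakly star in }L^{\infty}(0,\infty;L^{2}(\Omega)),\\[2pt]
\chi\nabla y_{k}\to G:=\nabla(\chi y)-y\nabla\chi\quad\text{weakly star in }L^{\infty}(0,\infty;L^{2}(\Omega)),\\[2pt]
\chi y_{k}\to\chi y\quad\text{strongly in }L^{2}((0,s_1)\times\Omega),\quad\forall s_1>0 .
\end{array}
\right.
\]
From \eqref{en} and \eqref{bad} we get $y_{s}=0$ in $(0,\infty)\times\omega$. Moreover, $\lambda_{k}^{-2}|b(y_{k},\varphi)|\le\lambda_{k}^{-1}b(\varphi,\varphi)^{1/2}$ for $\varphi\in\V$. So the limit of \eqref{fam} is
\begin{equation}\label{lim}
\frac{d^{2}}{ds^{2}}(y,\varphi)+(G,\chi\nabla\varphi)+(y,\varphi)_{\omega}=0,\qquad\forall\varphi\in\V .
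\end{equation}
In particular, $y_{ss}-\Delta y+1_{\omega}y=0$ in $(0,\infty)\times U$. Differentiating in $s$, we see that $y_{s}$, extended by zero, is a distributional solution of the free wave equation in $(0,\infty)\times\R^{2}$, supported in $(0,\infty)\times K$.

For each direction, the Radon transform of $y_{s}$ in $x$ solves the one-dimensional wave equation, and its support stays in $[-d,d]$ for all $s>0$. By d'Alembert's formula, it is zero. Hence $y_{s}=0$, so $y$ and $G$ do not depend on $s$.

Now take $\varphi=\int_{0}^{1}y_{k}\,ds$ in \eqref{lim} and let $k\to\infty$. We get $\|G\|^{2}+\|y\|_{\omega}^{2}=0$. Then $\nabla(\chi y)=G+y\nabla\chi=0$, and so $\chi y=0$.

Finally, for fixed $s_1$ and large $k$, \eqref{mult} and \eqref{bad} give
\[
s_1\Big(1-\frac1k\Big)\le C\Big(1+\int_{0}^{s_1}\|\chi y_{k}\|^{2}ds\Big).
\]
Letting $k\to\infty$, we find $s_1\le C$ for every $s_1>0$, which is impossible.
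\end{proof}

We fix $\lambda_{0}$ and $s_{0}$ as in Lemma 2.4. Let $\Y_\lambda$ be the space of all
\[
y\in C([0,s_{0}];\V)\cap C^{1}([0,s_{0}];L^{2}(\Omega))\quad\text{with}\quad y_{ss}+\lambda^{-2}Ay\in L^{2}((0,s_{0})\times\Omega),
\]
equipped with its natural norm. For $y\in\Y_\lambda$ and $h\in L^2((0,s_0)\times K)$, put
\[
L_{\lambda}y=\big(y_{ss}+\lambda^{-2}Ay-\Delta y\big)\big|_{(0,s_{0})\times K},\qquad
\|h\|_{1}=\int_{0}^{s_{0}}\|h(s)\|_{L^{2}(K)}\,ds .
\]

\begin{lemma}
For every $\lambda\ge\lambda_{0}$ there is a bounded linear map $(Y_{0},Y_{1},h)\mapsto y$ from $\HH\times\HH\times L^{2}((0,s_{0})\times K)$ to $\Y_\lambda$ such that
\[
L_{\lambda}y=h,\qquad(y,y_{s})|_{s=0}=Y_{0},\qquad(y,y_{s})|_{s=s_{0}}=Y_{1},
\]
and
\begin{equation}\label{rus}
\max_{0\le s\le s_{0}}|(y(s),y_{s}(s))|_{\lambda}\le5\big(|Y_{0}|_{\lambda}+|Y_{1}|_{\lambda}+\|h\|_{1}\big).
\end{equation}
\end{lemma}

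\begin{proof}
Extend $h$ by zero to $\omega$, and put
\[
H(s)=\int_{0}^{s}S^{\lambda}(s-s')(0,h(s'))\,ds' ,
\]
so that $|H(s)|_{\lambda}\le\|h\|_{1}$. The map $J(y,y')=(y,-y')$ is an isometry for $|\cdot|_\lambda$. We look for $y$ in the form
\begin{equation}\label{ans}
(y(s),y_{s}(s))=\big(S^{\lambda}(s)Z_{0}+H(s)\big)+JS^{\lambda}(s_{0}-s)JZ_{1}.
\end{equation}
The first term corresponds to a solution of \eqref{fam} with the right hand side $h$. The second corresponds to a solution of \eqref{fam} with $1_\omega y_{s}$ replaced by $-1_\omega y_{s}$. Since $\dv(\chi^{2}\nabla\,\cdot\,)$ is bounded from $\V$ to $L^{2}(\Omega)$ and coincides with $\Delta$ near $K$, we have $y\in\Y_\lambda$ and $L_{\lambda}y=h$. Moreover, $y$ depends continuously on $(Z_0,Z_1,h)$.

The conditions at $s=0$ and $s=s_{0}$ read
\[
Z_{0}+JS^{\lambda}(s_{0})JZ_{1}=Y_{0},\qquad Z_{1}+S^{\lambda}(s_{0})Z_{0}=Y_{1}-H(s_{0}).
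\]
By \eqref{contr}, this system is solved by a Neumann series, and
\[
\max\{|Z_{0}|_{\lambda},|Z_{1}|_{\lambda}\}\le2\big(|Y_{0}|_{\lambda}+|Y_{1}|_{\lambda}+\|h\|_{1}\big).
\]
Inserting this into \eqref{ans}, we obtain \eqref{rus}.
\end{proof}

For fixed states, \eqref{low} and \eqref{rus} only give $\|y\|_{H^{2}}=O(\lambda)$. To treat the cubic term of \eqref{eq} as a perturbation, we need $\|y\|_{H^{2}}=o(\lambda^{1/2})$. The next lemma gives $O(\lambda^{1/3})$. On $C([0,s_{0}];\V)$ we use the equivalent norm
\[
\|y\|_{*}=\max_{0\le s\le s_{0}}\big(\lambda^{-1/3}\|y(s)\|_{H^{2}}+\|y(s)\|_{L^{\infty}}\big).
\]
From \eqref{low} and Agmon's inequality $\|y\|_{L^{\infty}}\le C\|y\|^{1/2}\|y\|_{H^{2}}^{1/2}$, we have
\begin{equation}\label{star}
\|y\|_{*}\le C\lambda^{2/3}\max_{0\le s\le s_{0}}|(y(s),y_{s}(s))|_{\lambda},\qquad\forall y\in\Y_\lambda .
\end{equation}

\begin{lemma}
There is a constant $C_{0}$ with the following property. For every $\lambda\ge\lambda_{0}$ there exists a bounded linear map
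\[
\Lambda_{\lambda}:\HH\times\HH\times L^{2}((0,s_{0})\times K)\to\Y_\lambda
\]
such that $y=\Lambda_{\lambda}(Y_{0},Y_{1},h)$ satisfies
\begin{equation}\label{ends}
L_{\lambda}y=\lambda^{-2}h,\qquad(y,\lambda y_{s})|_{s=0}=Y_{0},\qquad(y,\lambda y_{s})|_{s=s_{0}}=Y_{1},
\end{equation}
\begin{equation}\label{key}
\|y\|_{*}\le C_{0}\big(\|Y_{0}\|_{\HH}+\|Y_{1}\|_{\HH}+\lambda^{-4/3}\|h\|_{1}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $Y_{0}=(u_{0},u_{1})$ and $Y_{1}=(z_{0},z_{1})$. We treat the low frequencies of $u_0$ and $z_0$ by explicit solutions of the wave equation, and the rest by Lemma 2.5.

Let $\Pi$ be the spectral projection of $A$ corresponding to $[0,\lambda^{8/3}]$. By the spectral theorem and \eqref{coer},
\[
\|\Pi u_{0}\|_{H^{2}}+\lambda^{-4/3}\|A\Pi u_{0}\|+\lambda^{4/3}\|u_{0}-\Pi u_{0}\|\le C\|u_{0}\|_{H^{2}} .
\]
Let $\phi=\chi\Pi u_{0}$, extended by zero to $\R^{2}$. Interior elliptic regularity gives
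\begin{equation}\label{phi}
\|\phi\|_{H^{2}}+\lambda^{-4/3}\|\phi\|_{H^{4}}\le C\|u_{0}\|_{H^{2}} .
\end{equation}
By interpolation, $\|u_{0}-\Pi u_{0}\|_{H^{1}}\le C\lambda^{-2/3}\|u_{0}\|_{H^{2}}$. So \eqref{up} implies
\begin{equation}\label{rest}
|(u_{0}-\Pi u_{0},\lambda^{-1}u_{1})|_{\lambda}\le C\lambda^{-2/3}\|Y_{0}\|_{\HH}.
\end{equation}

Choose an even real function $\eta\in C_{c}^{\infty}(-d-2,d+2)$ with $\eta=1$ on $[-d-1,d+1]$, and define the real function
\[
w(s,x)=\frac{1}{8\pi^{2}}\sum_{\pm}\int_{\R^{2}}e^{i(x\cdot\xi\pm s|\xi|)}\,\eta\Big(\frac{x\cdot\xi}{|\xi|}\pm s\Big)\,\widehat\phi(\xi)\,d\xi ,
\]
where $\widehat\phi(\xi)=\int e^{-ix\cdot\xi}\phi(x)dx$. For fixed $\xi$, each integrand depends only on $x\cdot\xi/|\xi|\pm s$. Hence $w_{ss}=\Delta w$. If $x\in\Omega$, the factor $\eta$ equals $1$ for $|s|\le1$, and equals $0$ for $s\ge2d+2$. Therefore, in $\Omega$,
\[
w(0)=\phi,\qquad w_{s}(0)=0,\qquad w(s)=0\ \text{ for }s\ge2d+2 .
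\]
The functions $x\mapsto\psi(x)\eta(x\cdot e\pm s)$, with $|e|=1$ and $s\in\R$, have a common compact support and uniformly bounded derivatives of each order. Thus, for every $n$,
\[
\big|\widehat{\psi w(s)}(\xi')\big|\le C_{n}\int_{\R^{2}}(1+|\xi'-\xi|)^{-n}|\widehat\phi(\xi)|\,d\xi .
\]
Using $1+|\xi'|\le(1+|\xi'-\xi|)(1+|\xi|)$ and Young's inequality, we get
\begin{equation}\label{pw}
\|\psi w(s)\|_{H^{j}}\le C\|\phi\|_{H^{j}},\qquad j=2,4 .
\end{equation}
Each derivative in $s$ adds a factor $1+|\xi|$ to the integrand. By dominated convergence, $\psi w\in C(\R;H^{4})\cap C^{2}(\R;H^{2})$.

Now put
\[
y^{0}(s)=\psi w(s)+\eta(s)(1-\psi)\Pi u_{0}.
\]
Both terms are continuous with values in $D(A)$ and of class $C^2$ with values in $\V$, so $y^{0}\in\Y_\lambda$. We have $(y^{0},y_{s}^{0})|_{s=0}=(\Pi u_{0},0)$, and $y^{0}$ vanishes near $s=s_{0}$. Since $y^{0}=w$ on $U$, we also have $L_{\lambda}y^{0}=\lambda^{-2}\Delta^{2}w$. By \eqref{phi} and \eqref{pw},
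\begin{equation}\label{y0}
\|y^{0}\|_{*}\le C\|u_{0}\|_{H^{2}},\qquad\|L_{\lambda}y^{0}\|_{1}\le C\lambda^{-2/3}\|u_{0}\|_{H^{2}} .
\end{equation}
Let $y^{1}$ be defined in the same way, with $z_{0}$ in place of $u_{0}$ and $s_{0}-s$ in place of $s$. Let $y^{2}$ be the function given by Lemma 2.5 for the data
\[
(u_{0}-\Pi u_{0},\lambda^{-1}u_{1}),\qquad(z_{0}-\Pi z_{0},\lambda^{-1}z_{1}),\qquad\lambda^{-2}h-L_{\lambda}y^{0}-L_{\lambda}y^{1}.
\]
Then $y=y^{0}+y^{1}+y^{2}$ depends linearly and continuously on $(Y_0,Y_1,h)$ and satisfies \eqref{ends}. By \eqref{rus}, \eqref{star}, \eqref{rest} and \eqref{y0},
\[
\|y^{2}\|_{*}\le C\lambda^{2/3}\Big(\lambda^{-2/3}\big(\|Y_{0}\|_{\HH}+\|Y_{1}\|_{\HH}\big)+\lambda^{-2}\|h\|_{1}\Big).
\]
Together with \eqref{y0} and its analogue for $y^1$, this gives \eqref{key}.
\end{proof}

We are ready to prove the theorem. Let $R>0$, and let $Y_{0}=(u_{0},u_{1})$ and $Y_{1}=(z_{0},z_{1})$ have norms at most $R$ in $\HH$. We first show that, for all $\lambda$ larger than some $\lambda(R)$, the state $Y_{0}$ can be steered to $Y_{1}$ in the time $s_{0}/\lambda$.

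Given $\lambda\ge\lambda_{0}$, take $W$ from Lemma 2.2 with $\delta=\lambda^{-2}$. Take also $\rho\in C_{c}^{\infty}(0,s_{0})$ such that
\begin{equation}\label{rho}
0\le\rho\le1,\qquad\int_{0}^{s_{0}}(1-\rho^{2})\,ds\le\lambda^{-2}.
\end{equation}
We seek the controlled solution in the form
\begin{equation}\label{u}
u(t)=y(\lambda t)+\lambda\rho(\lambda t)W,\qquad y\in\Y_\lambda,\quad0\le t\le s_{0}/\lambda .
\end{equation}
For every such $u$, the function
\begin{equation}\label{g}
g:=u_{tt}+Au+f(u)-[u,v(u)+F_{0}]-p
\end{equation}
belongs to $L^{2}((0,s_{0}/\lambda)\times\Omega)$. It is an admissible control as soon as it vanishes a.e. on $K$.

Since $W=0$ near $K$, we have on $K$, with $s=\lambda t$,
\[
u=y,\qquad D^2u=D^2y,\qquad u_{tt}+Au=\lambda^{2}L_{\lambda}y+\lambda^{2}\Delta y .
\]
Moreover, $v(u)=v(y)+2\lambda\rho\,v(W,y)+\lambda^{2}\rho^{2}v(W)$ and $[y,q]=\Delta y$. Thus $g=0$ on $K$ if and only if $L_{\lambda}y=\lambda^{-2}N(y)$, where $N(y)$ is the restriction to $(0,s_0)\times K$ of
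\[
[y,v(y)+F_{0}]+p-f(y)+2\lambda\rho\,[y,v(W,y)]+\lambda^{2}\rho^{2}[y,v(W)-q]-\lambda^{2}(1-\rho^{2})\Delta y .
\]
As $\rho$ vanishes near $0$ and $s_{0}$, we have $(u,u_{t})=(y,\lambda y_{s})$ at both ends of the time interval. In view of \eqref{ends}, it is therefore enough to find a fixed point of the map
\[
\mathcal{T}(y)=\Lambda_{\lambda}(Y_{0},Y_{1},N(y)),\qquad y\in C([0,s_0];\V).
\]

Put $r=2C_{0}(2R+1)$, and let $\|y\|_{*}\le r$, $\|\tilde y\|_{*}\le r$. Then $y(s)$ and $\tilde y(s)$ are bounded by $r\lambda^{1/3}$ in $H^{2}(\Omega)$ and by $r$ in $L^{\infty}(\Omega)$. We estimate the cubic term by \eqref{sharp}, the term $f(y)$ by means of $\max_{[-r,r]}|f'|$, and the two terms containing $W$ by \eqref{W} with $\delta=\lambda^{-2}$. This gives, for each $s$,
\[
\|N(y)(s)-N(\tilde y)(s)\|_{L^{2}(K)}\le C_{r}\big(\lambda^{2/3}+\lambda^{2}(1-\rho^{2}(s))\big)\|y(s)-\tilde y(s)\|_{H^{2}},
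\]
where $C_{r}$ does not depend on $\lambda$, $W$ or $\rho$. Integrating in $s$, using \eqref{rho} and enlarging $C_r$, we find
\[
\|N(y)-N(\tilde y)\|_{1}\le C_{r}\lambda\|y-\tilde y\|_{*}.
\]
Hence, by \eqref{key},
\[
\|\mathcal{T}(y)-\mathcal{T}(\tilde y)\|_{*}\le C_{0}C_{r}\lambda^{-1/3}\|y-\tilde y\|_{*},
\]
\[
\|\mathcal{T}(0)\|_{*}\le C_{0}\big(2R+\lambda^{-4/3}s_{0}\|p-f(0)\|\big).
\]
Choose $\lambda(R)\ge\lambda_0$ so that $C_{0}C_{r}\lambda^{-1/3}\le\frac12$ and $\lambda^{-4/3}s_{0}\|p-f(0)\|\le1$ for $\lambda\ge\lambda(R)$. Then $\mathcal{T}$ is a contraction of the closed ball $\{\|y\|_{*}\le r\}$ into itself. Its fixed point lies in $\Y_\lambda$, and \eqref{u}--\eqref{g} define a weak solution and a control which join $Y_{0}$ to $Y_{1}$ in the time $s_{0}/\lambda$.

For fixed $\lambda$, the functions $W$ and $\rho$ do not depend on $Y_0$ and $Y_1$. The contraction is uniform in these states, so the fixed point $y$ is a Lipschitz function of $(Y_{0},Y_{1})$ with values in $C([0,s_0];\V)$. The same is then true of $N(y)$ in $L^{2}((0,s_0)\times K)$, hence of $y=\mathcal T(y)$ in $\Y_\lambda$, and hence of $g$ in $L^{2}((0,s_0/\lambda)\times\omega)$.

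Finally, let $T>0$ be arbitrary. Choose $n\in\mathbb{N}$ such that $\lambda:=ns_{0}/T\ge\lambda(R)$, and divide $[0,T]$ into $n$ intervals of length $s_{0}/\lambda$. On the first interval we steer $Y_{0}$ to $Y_{1}$, and on each of the others we steer $Y_{1}$ to itself. The concatenation is a weak solution of \eqref{eq}--\eqref{ic} on $[0,T]$ with $(u(T),u_{t}(T))=Y_{1}$. Its control belongs to $L^{2}((0,T)\times\omega)$ and is a Lipschitz function of $(Y_0,Y_1)$ for $\|Y_0\|_{\HH},\|Y_1\|_{\HH}\le R$. Since $R$ is arbitrary, Theorem 1.1 is proved. \qed

\begin{thebibliography}{99}

\bibitem{FHLT} A. Favini, M. A. Horn, I. Lasiecka, D. Tataru, Global existence, uniqueness and regularity of solutions to a von K\'arm\'an system with nonlinear boundary dissipation, Differential Integral Equations, 9 (1996) 267--294; Addendum, 10 (1997) 197--200.

\bibitem{CL} I. Chueshov, I. Lasiecka, Von Karman Evolution Equations: Well-posedness and Long-Time Dynamics, Springer, 2010.

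\bibitem{Lions} J.-L. Lions, Contr\^olabilit\'e exacte, perturbations et stabilisation de syst\`emes distribu\'es, Tomes 1 et 2, Masson, 1988.

\bibitem{LT} I. Lasiecka, R. Triggiani, Exact controllability of semilinear abstract systems with application to waves and plates boundary control problems, Appl. Math. Optim., 23 (1991) 109--154.

\bibitem{Zhang} X. Zhang, Exact controllability of semilinear plate equations, Asymptotic Analysis, 27 (2001) 95--125.

\bibitem{Lagnese} J. Lagnese, Local controllability of dynamic von K\'arm\'an plates, Control Cybernet., 19 (1990) 155--168.

\bibitem{CT} N. C\^{\i}ndea, M. Tucsnak, Local exact controllability for Berger plate equation, Math. Control Signals Systems, 21 (2009) 93--110.

\bibitem{DLZ} B. Dehman, G. Lebeau, E. Zuazua, Stabilization and control for the subcritical semilinear wave equation, Ann. Sci. \'Ecole Norm. Sup., 36 (2003) 525--551.

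\bibitem{JL} R. Joly, C. Laurent, A note on the semiglobal controllability of the semilinear wave equation, SIAM J. Control Optim., 52 (2014) 439--450.

\bibitem{ET} M. Eller, D. Toundykov, Semiglobal exact controllability of nonlinear plates, SIAM J. Control Optim., 53 (2015) 2480--2513.

\bibitem{GLW} P. G. Geredeli, I. Lasiecka, J. T. Webster, Smooth attractors of finite dimension for von Karman evolutions with nonlinear frictional damping localized in a boundary layer, J. Differential Equations, 254 (2013) 1193--1229; arXiv:1201.6072.

\bibitem{SK} S. Simsek, A. Khanmamedov, Exponential decay of solutions for the plate equation with localized damping, Math. Methods Appl. Sci., 38 (2015) 1767--1780.

\bibitem{Russell} D. L. Russell, Controllability and stabilizability theory for linear partial differential equations: recent progress and open questions, SIAM Review, 20 (1978) 639--739.

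\bibitem{Coron} J.-M. Coron, Control and Nonlinearity, Mathematical Surveys and Monographs 136, Amer. Math. Soc., 2007.

\bibitem{LP} M. Lewicka, M. R. Pakzad, Convex integration for the Monge--Amp\`ere equation in two dimensions, Anal. PDE, 10 (2017) 695--727.

\end{thebibliography}
\end{document}
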